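\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks,citecolor=red]{hyperref}
\calclayout
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\re}{\mathbb{R}}
\newcommand{\ree}{\mathbb{R}^{n+1}}
\newcommand{\om}{\Omega}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\step}[2]{\smallskip\noindent\textbf{Step #1.} \emph{#2}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[A Two Phase Problem without Ahlfors Regularity]{The Two Phase Free Boundary Problem for Poisson Kernels without Ahlfors Regularity}
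\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\om_1,\om_2\subset\ree$, $n\ge1$, be disjoint domains with a common boundary of locally finite $H^n$ measure, and with Poisson kernels $k_1,k_2$. We show that if $\log k_1$ and $\log k_2$ are in $VMO_{loc}$, then the boundary is locally Ahlfors-David regular and vanishing Reifenberg flat, and its unit normal is in $VMO_{loc}$. Earlier versions of this theorem assumed a two sided chord-arc condition (Kenig and Toro), uniform rectifiability (Bortz and Hofmann), or Ahlfors-David regularity (Bortz, Engelstein, Goering, Toro and Zhao). We deduce the result from a scale invariant local estimate, with purely dimensional constants, in which the oscillation of the normal is bounded linearly by that of $\log(k_1/k_2)$. The linear rate is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Alt and Caffarelli \cite{AC} and Jerison \cite{J} proved that a sufficiently flat domain with Ahlfors-David regular (``ADR'') boundary is of class $C^{1,\alpha}$ if its Poisson kernel $k$ satisfies $\log k\in C^\alpha$. Kenig and Toro \cite{KT1,KT2,KT3} treated the end point $\alpha=0$: under the same background hypotheses, $\log k$ has vanishing mean oscillation if and only if the unit normal $\nu$ does. In this one phase problem, both background hypotheses are needed. There are cones with constant Poisson kernel \cite{KT2}, even among two sided chord-arc domains in $\re^4$ \cite{AMT}. There are also bounded domains of finite surface area whose Poisson kernel is constant, but whose boundary is not ADR \cite{LV1,LV2}.

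In the two phase problem, one assumes that $\log k_1,\log k_2\in VMO_{loc}$, where $k_1$ and $k_2$ are the Poisson kernels of the two sides of the boundary. Kenig and Toro \cite{KT4} showed that flatness is then unnecessary: $\nu\in VMO_{loc}$ provided that both sides are chord-arc domains. Bortz and Hofmann \cite{BH} gave a proof by layer potentials which, for finite poles, requires only that the boundary be uniformly rectifiable and agree a.e.\ with the measure theoretic boundary. The strongest result known to us is that of Bortz, Engelstein, Goering, Toro and Zhao \cite[Theorem 1.1]{BEGTZ}. For $n\geq2$, and for complementary domains in $\ree$ with a common ADR boundary, they show that $\log k_1,\log k_2\in VMO_{loc}$ if and only if both are vanishing chord-arc domains. In a related problem, Tolsa and Toro \cite{TT}, building on work of Prats and Tolsa \cite{PT}, obtain the ADR property as a conclusion. Their analytic hypothesis concerns only the ratio of the two harmonic measures, but they must assume Reifenberg flatness.

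Here we show that neither Ahlfors-David regularity nor flatness need be assumed. We ask only that surface measure be locally finite, which is needed in order to define $VMO_{loc}$. The terminology is explained in Section \ref{sdef}; in particular, $\Theta(x,r)$ measures Reifenberg flatness, and $\alpha_n$ is the volume of the unit ball of $\re^n$.

\begin{theorem}\label{T1}
Let $n\geq1$, and let $\om_1,\om_2\subset\ree$ be disjoint domains with the same boundary $E$. Suppose that $\sigma:=H^n|_E$ is locally finite. Suppose also that for some choice of poles, each finite or infinite, the Poisson kernels $k_1,k_2$ of $\om_1,\om_2$ exist and satisfy $\log k_1,\log k_2\in VMO_{loc}(d\sigma)$. Then $\om_2=\ree\setminus\overline{\om_1}$, the outer unit normal $\nu$ to $\om_1$ exists $\sigma$-a.e., $\nu\in VMO_{loc}(d\sigma)$, and
\begin{equation}\label{eqT1}
\lim_{r\to0}\,\sup_{x\in K}\left(\left|\frac{\sigma(B(x,r))}{\alpha_nr^n}-1\right|+\Theta(x,r)\right)=0
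\end{equation}
for every compact $K\subset E$. If $\log k_1,\log k_2\in VMO(d\sigma)$, then $\nu\in VMO(d\sigma)$, and \eqref{eqT1} holds with $K=E$.
\end{theorem}

Thus, when $E$ is compact, $\om_1$ and $\om_2$ are vanishing chord-arc domains, and the equivalence in \cite[Theorem 1.1]{BEGTZ} holds with ``ADR'' replaced by ``$H^n(E)<\infty$''.

Theorem \ref{T1} follows from a local estimate for \emph{two phase pairs} (Definition \ref{defpair}). The Green functions of $\om_1$ and $\om_2$ form such a pair in any open set that avoids the poles. We write $\|f\|_{*,V}$ for the $BMO$ seminorm of $f$ in an open set $V$.

\begin{theorem}\label{T2}
There are constants $\epsilon_0\in(0,1)$ and $C$, depending only on $n$, with the following property. Consider a two phase pair in $B(x,R)$, with $x\in E$, and suppose that
\[
\epsilon:=\|\log k_1\|_{*,B(x,R)}+\|\log k_2\|_{*,B(x,R)}\le\epsilon_0 .
\]
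Let $0<r\le\epsilon_0R$, and set $\Lambda:=\|\log(k_1/k_2)\|_{*,B(x,R)}+(r/R)^{1/2}$. Then:
\begin{enumerate}
\item $|\sigma(B(x,r))/(\alpha_nr^n)-1|\le1/2$. The bound $1/2$ may be replaced by any $\delta>0$, if $\epsilon$ and $r/R$ are small enough depending only on $n$ and $\delta$.
\item $\Theta(x,r)\le C\Lambda$.
\item $\nu$ exists $\sigma$-a.e.\ in $B(x,r)$, and
\[
\|\nu\|_{*,B(x,r)}+\|\log k_1\|_{*,B(x,r)}+\|\log k_2\|_{*,B(x,r)}\le C\Lambda .
\]
\end{enumerate}
\end{theorem}

Quantitative versions of the two phase theorem appear in \cite{BE,BEGTZ,PT}, under geometric hypotheses on which the constants depend. The argument of \cite{BH} bounds the oscillation of $\nu$ by a small power of $\epsilon$. We have not found the linear bound in the literature, even for chord-arc domains. It is optimal; see Remark \ref{rsharp}. We do not claim that the exponent $1/2$ in the term $(r/R)^{1/2}$ is optimal. That term disappears when the poles are at infinity.

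\begin{corollary}\label{c1}
Let $\om_1,\om_2$ be disjoint domains with a common boundary $E$ of locally finite $H^n$ measure, and with Poisson kernels $k_1,k_2$.
\begin{enumerate}
\item If both poles are at infinity, and $\|\log k_1\|_{BMO}+\|\log k_2\|_{BMO}\le\epsilon_0$, then $E$ is ADR with a dimensional constant, and
\[
\|\nu\|_{BMO}+\sup_{x\in E,\,r>0}\Theta(x,r)\le C\,\|\log(k_1/k_2)\|_{BMO}.
\]
\item If $E$ is compact, $\log k_1\in C^\alpha(E)$ with $0<\alpha<1$, and $\log k_2\in VMO(d\sigma)$, then $E$ is locally the graph of a $C^{1,\alpha}$ function.
\end{enumerate}
\end{corollary}

For (1), let $R\to\infty$ in Theorem \ref{T2}. For (2), Theorem \ref{T1} supplies the flatness and the ADR property needed to apply \cite{AC,J}, as in the corresponding corollary of \cite{BH}.

Let us describe the proof. At the outset $\sigma$ need not be doubling, so the usual John-Nirenberg inequality is unavailable, and we have no bounds for singular integrals on $E$. For the first difficulty, we prove a John-Nirenberg inequality on any single ball that happens to be doubling (Lemma \ref{lJN}). Its hypothesis is of the type used by Str\"omberg \cite{S}, and the use of Besicovitch's covering theorem follows Tolsa \cite{T1}.

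Along a sequence of such balls, the difference $v$ of the normalized Green functions converges to a harmonic function; this is the blow-up of \cite{KT4}. The main point is to show that no surface area is lost in the limit. We do this in Lemma \ref{lgraph}, by Lipschitz truncation in the spirit of \cite{AF}. The function $v$ is Lipschitz on the set where the maximal Riesz transform of $\Delta v$ is bounded (compare \cite{CV}). We extend it from that set, and take the zero set of the extension. This is a Lipschitz graph, on which singular integral estimates are available, and they show that most of the graph lies in $E$. The lemma plays the part that the rectifiability criterion of \cite{GT} plays in \cite{PT}. Finally, a point selection argument shows that if the upper ADR bound fails, then it fails on a ball to which the blow-up applies.

\subsection{Notation and Definitions}\label{sdef}

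\begin{list}{$\bullet$}{\leftmargin=0.4cm \itemsep=0.15cm}
\item The positive constants $c,C$ may change from line to line. Unless we say otherwise, they depend only on $n$.

\item Balls are open subsets of $\ree$. We write $B_t:=B(0,t)$, and $tQ$ for the concentric dilate of a ball $Q$. Lebesgue measure is denoted by $|A|$, and $H^n$ is normalized to agree with Lebesgue measure on hyperplanes. We set $t^\pm:=\max(\pm t,0)$.

\item $\Delta$ is the distributional Laplacian, and $\cE$ is its fundamental solution, with $\Delta\cE=\delta_0$.

\item We fix a radial function $0\le\phi\in C_c^\infty(B_1)$ of integral one, and set $\phi_s(X):=s^{-n-1}\phi(X/s)$ and $\cE_s:=\cE*\phi_s$. Then $\cE_s=\cE$ outside $B_s$, and for all $n\geq 1$,
\begin{equation}\label{eqker}
\begin{split}
|\nabla^m\cE_s(X)|&\le C(s+|X|)^{1-n-m},\qquad m=1,2,\\
|\cE(X)-\cE_s(X)|&\le Cs^{1/2}|X|^{1/2-n}\,1_{B_s}(X).
\end{split}
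\end{equation}
\end{list}

\begin{definition}[\textbf{Two phase pair}]\label{defpair}
Let $U\subset\ree$ be open. Let $\om_1,\om_2$ be disjoint open sets with $U\cap\partial\om_1=U\cap\partial\om_2=:E$, and suppose that $\sigma:=H^n|_E$ is finite on compact subsets of $U$. Two non-negative subharmonic functions $u_1,u_2$ in $U$ form a \emph{two phase pair} if, for $i=1,2$,
\[
u_i>0\ \text{ in }U\cap\om_i,\qquad u_i=0\ \text{ in }U\setminus\overline{\om_i},\qquad \Delta u_i=k_i\,\sigma,
\]
where $\log k_i\in L^1_{loc}(d\sigma)$. We write
\[
v:=u_1-u_2,\qquad \theta(x,r):=\frac{\sigma(B(x,r))}{\alpha_nr^n}.
\]
\end{definition}

Since $|E|=0$, we have $u_1=v^+$ and $u_2=v^-$ a.e., and $\{v>0\}=U\cap\om_1$ up to a null set. Moreover $\supp\sigma=E$. Indeed, a ball $B\subset U$ centered on $E$ contains two small balls of equal radius, one in each $\om_i$. Every segment joining corresponding points of these balls meets $E$, so $E\cap B$ has a projection of positive $H^n$ measure.

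The class of two phase pairs is preserved if we multiply each $u_i$ by its own positive constant. It is also preserved by the rescaling $u_i(y+sX)/s$, which replaces $k_i$ by $k_i(y+sX)$.

\begin{definition}[\textbf{Poisson kernels}]
Let $\om_1,\om_2$ be disjoint domains with a common boundary $E$ of locally finite $H^n$ measure. For a finite pole $X_i\in\om_i$, let $u_i$ be the upper semicontinuous regularization of the Green function of $\om_i$, extended by zero. It is classical that $u_i$ is subharmonic in $\ree\setminus\{X_i\}$, and that there $\Delta u_i$ is harmonic measure with pole at $X_i$; see \cite{AG}. For a pole at infinity, $u_i$ is any positive harmonic function in $\om_i$ that vanishes continuously on $E$, extended by zero, and harmonic measure is defined to be $\Delta u_i$. In either case, the \emph{Poisson kernel exists} if $\Delta u_i=k_i\sigma$ away from the pole, for some function $k_i$. If also $\log k_i\in L^1_{loc}(d\sigma)$ for $i=1,2$, then $u_1,u_2$ form a two phase pair in the complement of the poles.
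\end{definition}

\begin{definition}[\textbf{BMO, VMO and VMO$_{loc}$}]
For $f\in L^1_{loc}(d\sigma)$, possibly vector valued, and for an open set $V\subset U$, we set $f_B:=\fint_Bf\,d\sigma$ and
\[
\|f\|_{*,V}:=\sup_B\fint_B|f-f_B|\,d\sigma,
\]
where the supremum runs over balls $B$ centered on $E$ with $\overline B\subset V$. When $E$ is closed in $\ree$, we put $\|f\|_{BMO}:=\|f\|_{*,\ree}$, and we say that $f\in VMO_{loc}(d\sigma)$ if
\[
\lim_{r\to0}\,\sup_{x\in K}\|f\|_{*,B(x,r)}=0
\]
for each compact $K\subset E$. We say that $f\in VMO(d\sigma)$ if this holds with $K=E$.
\end{definition}

\begin{definition}[\textbf{ADR and flatness}]
The set $E$ is \emph{ADR} if $\theta(x,r)$ lies between two positive constants for all $x\in E$ and $0<r<\operatorname{diam}E$. For $x\in E$, we let $\Theta(x,r)$ be the infimum of those $\delta>0$ for which there is a unit vector $e$ with
\begin{align*}
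\{X\in B(x,r):e\cdot(X-x)>\delta r\}&\subset\om_1,\\
\{X\in B(x,r):e\cdot(X-x)<-\delta r\}&\subset\om_2 .
\end{align*}
These inclusions imply that, within $B(x,r)$, the set $E$ is at Hausdorff distance at most $C\delta r$ from a hyperplane through $x$. Thus $\Theta$ records both Reifenberg flatness and the separation property.
\end{definition}

\begin{definition}[\textbf{The unit normal}]\label{defnu}
The measure theoretic boundary $\partial_*\om_1$ is the set of points at which both $\om_1$ and its complement have positive upper Lebesgue density. Since $\sigma$ is locally finite, $\om_1$ has locally finite perimeter in $U$. Hence at $H^n$-a.e.\ $y\in U\cap\partial_*\om_1$ there is a unit vector $\nu(y)$, the \emph{outer unit normal}, such that the sets $(\om_1-y)/s$ converge locally in measure to $\{Y:\nu(y)\cdot Y<0\}$ as $s\to0$. If $\Gamma$ is a Lipschitz graph, then $\nu$ is normal to $\Gamma$ at $H^n$-a.e.\ point of $\Gamma\cap U\cap\partial_*\om_1$. See \cite[Chapter 5]{EG} and \cite[Chapters 10 and 15]{Mag}.
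\end{definition}

\subsection{Preliminary Estimates and Observations}

In the first two lemmas, $E$ and $\sigma$ are as in Definition \ref{defpair}. The doubling condition is imposed on one ball only.

\begin{lemma}\label{lJN}
Given $D\ge2$, there is $\eta=\eta(n,D)\in(0,1)$ with the following property. Let $Q$ be a ball centered on $E$, with $\overline{5Q}\subset U$ and $\sigma(5Q)\le D\sigma(Q)$. Let $f$ be a measurable function on $E\cap5Q$ with values in $\re^d$, and let $a>0$. Suppose that for each ball $B\subset5Q$ centered on $E$, there is $c_B\in\re^d$ such that
\begin{equation}\label{eqStr}
\sigma(\{y\in B:|f(y)-c_B|>a\})\le\eta\,\sigma(B).
\end{equation}
Then
\[
\sigma(\{y\in Q:|f(y)-c_Q|>10ma\})\le2^{1-m}D\,\sigma(Q),\qquad m=1,2,\dots
\]
\end{lemma}

\begin{proof}
We may assume that $Q=B_1$, $a=1$ and $c_Q=0$. We take $\eta\le1/(4D)$. Suppose that $B'\subset B''\subset B_5$ are centered on $E$, and that $\sigma(B'')\le D\sigma(B')$. Then the two exceptional sets in \eqref{eqStr} cannot cover $E\cap B'$, and so
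\begin{equation}\label{eqcomp}
|c_{B'}-c_{B''}|\le2 .
\end{equation}

Two distinct spheres meet in an $H^n$-null set, so only countably many spheres have positive $\sigma$ measure. Hence for $\sigma$-a.e.\ $y\in E\cap B_2$, the function $r\mapsto\sigma(B(y,r))$ is positive and continuous on $(0,3]$, and tends to zero with $r$. Also, $\sigma$-a.e.\ $y$ is a point of approximate continuity of $f$. We consider only points $y$ with these properties. For such $y$, choose radii $3=r_0>r_1>\cdots$, necessarily tending to zero, with
\[
\sigma(B(y,r_i))=2^{-i}\sigma(B(y,3)),
\]
and write $c_i:=c_{B(y,r_i)}$. Since $B_1\subset B(y,3)\subset B_5$, \eqref{eqcomp} gives $|c_0|\le2$ and $|c_{i+1}-c_i|\le2$. By approximate continuity, $|c_i-f(y)|\le2$ for large $i$.

Set $A_m:=\{|f|>10m\}$, and let $y\in A_{m+1}\cap B_2$, with $m\geq 1$. There is a first index $i$ with $|c_i|>10m+2$. It satisfies $|c_i|\le10m+4$ and $i>5m$. By \eqref{eqStr}, the ball $Q_y:=B(y,r_i)$ therefore satisfies
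\begin{equation}\label{eqQy}
\begin{gathered}
\sigma(Q_y\cap A_{m+1})\le\eta\,\sigma(Q_y),\qquad \sigma(Q_y)\le2\sigma(Q_y\cap A_m),\\
\sigma(Q_y)\le2^{-5m}\sigma(B_5).
\end{gathered}
\end{equation}
Now let $t_m:=1+2^{-(m-1)/(n+1)}$, $\tau_m:=t_m-t_{m+1}$, and $S_m:=\sigma(A_m\cap B_{t_m})$. By Besicovitch's theorem, we can cover almost all of $A_{m+1}\cap B_{t_{m+1}}$ by countably many of the balls $Q_y$, centered in that set, with overlap at most $N=N(n)$. Those of radius at most $\tau_m$ lie in $B_{t_m}$. By comparing volumes, the number of the others is at most $N(5/\tau_m)^{n+1}\le C2^m$. Hence \eqref{eqQy} yields
\[
S_{m+1}\le\eta\sum\sigma(Q_y)\le2\eta NS_m+C\eta\,2^{-4m}\sigma(B_5).
\]
Since $S_1\le\sigma(B_5)$, induction gives $S_m\le2^{1-m}\sigma(B_5)$, provided that $\eta$ is small.
\end{proof}

\begin{lemma}\label{lexp}
Let $1\le p<\infty$. Let $Q$ be a ball centered on $E$, with $6Q\subset U$ and $\sigma(5Q)\le D\sigma(Q)$. If $f$ is real valued, and $\|f\|_{*,6Q}$ is small enough depending on $n,D,p$, then
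\[
\left(\fint_Q\big|e^{f-f_Q}-1\big|^p\,d\sigma\right)^{1/p}\le C(n,D,p)\,\|f\|_{*,6Q}.
\]
\end{lemma}

\begin{proof}
By Chebyshev's inequality, \eqref{eqStr} holds with $c_B=f_B$, for any $a>\|f\|_{*,6Q}/\eta$. Since $|e^t-1|\le|t|e^{|t|}$, Lemma \ref{lJN} bounds the $p$-th power of the left hand side by
\[
\sum_{m\ge0}2^{1-m}D\,\big(10(m+1)a\big)^pe^{10(m+1)ap}.
\]
This is at most $C(D,p)a^p$ when $e^{10ap}\le3/2$.
\end{proof}

The next lemma is a standard comparison between a subharmonic function and its Riesz measure.

\begin{lemma}\label{lsup}
Let $u\ge0$ be subharmonic near $\overline{B_{2t}}$, and suppose that $|\{u=0\}\cap B_t|\ge\beta|B_t|$, with $\beta>0$. Then $\sup_{B_t}u\le C\beta^{-1}t^{1-n}\,\Delta u(B_{2t})$.
\end{lemma}

\begin{proof}
In $B_{2t}$, write $u=h-P$, where $h\ge u\geq 0$ is harmonic and $P$ is the Green potential of $\Delta u$. Then $\int_{B_{2t}}P\le Ct^2\Delta u(B_{2t})$. Since $h=P$ on $\{u=0\}$, we have $\beta|B_t|\inf_{B_t}h\le\int_{B_{2t}}P$. Now apply Harnack's inequality to $h$.
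\end{proof}

For a finite signed measure $\mu$ with compact support, we define
\[
\cT\mu(X):=\sup_{s>0}\left(\frac{|\mu|(B(X,s))}{s^n}+\bigg|\int_{|X-Y|\ge s}\nabla\cE(X-Y)\,d\mu(Y)\bigg|\right).
\]
We need one fact about singular integrals. It is a consequence of the $L^2$ boundedness of the Riesz transforms on Lipschitz graphs \cite{CMM}; see \cite[Chapter 20]{M} or \cite[Chapter 2]{T2}. Note that $\mu$ need not be supported on the graph.

\begin{lemma}[\cite{CMM,M,T2}]\label{lweak}
Let $\Gamma\subset\ree$ be the graph of a Lipschitz function on a hyperplane, with Lipschitz constant at most $1$. Then
\[
H^n(\{y\in\Gamma:\cT\mu(y)>\lambda\})\le C\lambda^{-1}|\mu|(\ree),\qquad \lambda>0 .
\]
\end{lemma}

\begin{lemma}\label{llip}
Let $w:=\cE*\mu$. If $\cT\mu(X)\le\lambda$, then the integral defining $w(X)$ converges absolutely, and
\begin{equation}\label{eqlip}
\fint_{B(X,s)}|w(Y)-w(X)|\,dY\le C\lambda s,\qquad s>0 .
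\end{equation}
Consequently, $w$ is $C\lambda$-Lipschitz on $\{\cT\mu\le\lambda\}$.
\end{lemma}

\begin{proof}
Let $w_s:=\cE_s*\mu$. We use \eqref{eqker}, together with the bound $|\mu|(B(X,t))\le\lambda t^n$. First,
\[
|w(X)-w_s(X)|\le Cs^{1/2}\int_{B(X,s)}|X-Z|^{1/2-n}\,d|\mu|(Z)\le C\lambda s,
\]
and this also shows the absolute convergence. Next,
\[
\fint_{B(X,s)}|w-w_s|\,dY\le Cs^{-n-1}\|\cE-\cE_s\|_{L^1}\,|\mu|(B(X,2s))\le C\lambda s .
\]
Finally, $|\nabla w_s(X)|\le C\,\cT\mu(X)\le C\lambda$, while in $B(X,s)$,
\[
|\nabla^2w_s|\le C\int(s+|X-Z|)^{-n-1}\,d|\mu|(Z)\le C\lambda/s .
\]
Thus $|w_s-w_s(X)|\le C\lambda s$ in $B(X,s)$, and \eqref{eqlip} follows. For the last assertion, apply \eqref{eqlip} to the balls $B(X,s)\subset B(X',2s)$, where $s=|X-X'|$.
\end{proof}

We come to the main lemma. It assumes no bound on $\sigma$, and no bound on the oscillation of $k_1$ or $k_2$.

\begin{lemma}\label{lgraph}
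There is $\lambda_0=\lambda_0(n)>0$ with the following property. Let $u_1,u_2$ be a two phase pair in $B_5$, let $e$ be a unit vector, and let $0<\lambda\le\lambda_0$ and $0<\tau\le1$. Suppose that
\[
\int_{B_4}|v(X)-e\cdot X|\,dX\le\lambda,\qquad|\Delta v|(B_4)\le\tau\lambda .
\]
Then there is a Borel set $G\subset E\cap B_1$, with $\sigma(G)\ge\alpha_n-C(\lambda+\tau)$, on which $\nu$ exists and
\[
|k_1-1|+|k_2-1|+|\nu+e|\le C\lambda .
\]
\end{lemma}

\begin{proof}
Let $\mu:=(\Delta v)|_{B_4}$ and $w:=\cE*\mu$. Then $v=h+w$ a.e.\ in $B_4$, with $h$ harmonic. Since $\|w\|_{L^1(B_4)}\le C\lambda$, interior estimates give
\[
|h-e\cdot X|+|\nabla h-e|\le C\lambda\quad\text{in }B_3 .
\]
On the set $A:=\{X\in B_2:\cT\mu(X)\le\lambda\}$, define $\psi(X):=h(X)-e\cdot X+w(X)$. By Lemma \ref{llip}, $\psi$ is $C\lambda$-Lipschitz on $A$, and
\begin{equation}\label{eqpsi}
\fint_{B(X,s)}|v(Y)-e\cdot Y-\psi(X)|\,dY\le C\lambda s,\qquad X\in A,\quad0<s\le1 .
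\end{equation}
The case $s=1$ shows that $|\psi|\le C\lambda$ on $A$. Extend $\psi$ to a $C\lambda$-Lipschitz function on $\ree$, with $|\psi|\le C\lambda$, and set
\[
\Gamma:=\{X\in\ree:e\cdot X+\psi(X)=0\},\qquad G_0:=\Gamma\cap A\cap B_1 .
\]
If $\lambda_0$ is small, then $\Gamma$ is the graph of a function on $e^\perp$ whose supremum norm and Lipschitz constant are at most $C\lambda\le1$. Hence $H^n(\Gamma\cap B_1)\ge\alpha_n-C\lambda$, and by Lemma \ref{lweak},
\begin{equation}\label{eqG0}
H^n(G_0)\ge\alpha_n-C(\lambda+\tau).
\end{equation}
For $y\in G_0$, \eqref{eqpsi} becomes
\begin{equation}\label{eqlin}
\fint_{B(y,s)}|v(Y)-e\cdot(Y-y)|\,dY\le C\lambda s,\qquad0<s\le1 .
\end{equation}

Fix a radial $\zeta\in C_c^\infty(B_1)$ with $\int_{e^\perp}\zeta\,dH^n=1$. Recall that $u_1=v^+$ and $u_2=v^-$ a.e., and that $\Delta(e\cdot Y)^\pm=H^n|_{e^\perp}$. Testing $\Delta u_i=k_i\sigma$ against $\zeta((Y-y)/s)$, and using \eqref{eqlin}, we obtain
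\begin{equation}\label{eqtest}
\left|s^{-n}\int\zeta\Big(\frac{Y-y}{s}\Big)k_i(Y)\,d\sigma(Y)-1\right|\le C\lambda,\qquad y\in G_0,\quad 0<s\le 1 .
\end{equation}
The absolutely continuous part of $k_i\sigma$ with respect to $H^n|_\Gamma$ has density $k_i1_E$, and $\Gamma$ has $n$-dimensional density one at $H^n$-a.e.\ point. By the differentiation theorem for Radon measures,
\[
\lim_{s\to0}\frac1{\alpha_ns^n}\int_{B(y,s)}k_i\,d\sigma=k_i(y)1_E(y)\quad\text{for $H^n$-a.e.\ }y\in\Gamma\cap B_1 .
\]
Since $\zeta$ is radial, the normalized integral in \eqref{eqtest} has the same limit. Thus $|k_i1_E-1|\le C\lambda<1$ at $H^n$-a.e.\ point of $G_0$. In particular, $H^n(G_0\setminus E)=0$.

It remains to consider $\nu$. Let $y\in G_0$. At almost every point $Y\in B(y,s)$ that lies in exactly one of the sets $\om_1$ and $\{e\cdot(Y-y)>0\}$, the integrand in \eqref{eqlin} is at least $|e\cdot(Y-y)|$. Such points therefore form a set of measure at most $C\lambda^{1/2}s^{n+1}$. If $\lambda_0$ is small, it follows that $y\in\partial_*\om_1$, and that $|\nu(y)+e|<1$ whenever $\nu(y)$ exists. By Definition \ref{defnu}, at $H^n$-a.e.\ $y\in G_0$ the vector $\nu(y)$ exists and is normal to $\Gamma$, so that it lies within $C\lambda$ of $e$ or of $-e$. The first alternative has just been excluded. We obtain $G$ by removing a null set from $G_0$.
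\end{proof}

We now identify the limits of two phase pairs along doubling balls. No bound on $\sigma_j(B_1)$, from above or from below, is assumed in the next lemma.

\begin{lemma}\label{lcomp}
Let $u_1^j,u_2^j$ be two phase pairs in $B_{M_j}$, where $M_j\to\infty$ and $0\in E_j$. Normalize them so that $\int_{B_1}\log k_i^j\,d\sigma_j=0$, $i=1,2$. Suppose that
\[
\epsilon_j:=\|\log k_1^j\|_{*,B_{M_j}}+\|\log k_2^j\|_{*,B_{M_j}}\to0,
\]
and that
\begin{equation}\label{eqgrowth}
\limsup_{j\to\infty}\frac{\sigma_j(B_t)}{\sigma_j(B_1)}<\infty\qquad\text{for every }t>1 .
\end{equation}
Then there is an affine function $\ell$, with $|\nabla\ell|=1$, such that along a subsequence, $u_1^j\to\ell^+$ and $u_2^j\to\ell^-$ in $L^1_{loc}(\ree)$, and $\sigma_j\to H^n|_{\{\ell=0\}}$ weakly.
\end{lemma}

\begin{proof}
Set $m_j:=\sigma_j(B_1)$ and $w_i^j:=u_i^j/m_j$. Fix $t\ge1$, and choose $D$ so that $\sigma_j(B_{5t})\le Dm_j$ for large $j$. Then $|(\log k_i^j)_{B_t}|\le D\epsilon_j$, and Lemma \ref{lexp} gives
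\begin{equation}\label{eqTV}
\frac1{m_j}\int_{B_t}|k_i^j-1|\,d\sigma_j\to0 .
\end{equation}
Thus the measures $\Delta w_i^j$ are locally uniformly bounded, $\Delta w_i^j(B_1)\to1$, and $|\Delta(w_1^j-w_2^j)|(B_t)\to0$ for each $t$.

We claim that, along a subsequence, the functions $w_i^j$ are locally uniformly bounded. For each $j$, one of $w_1^j,w_2^j$ vanishes on at least half of $B_2$. By symmetry, we may suppose that it is always $w_1^j$. Lemma \ref{lsup} then bounds $w_1^j$ on each $B_t$, $t\ge2$, uniformly for large $j$. Testing against a cutoff function, we find that for large $j$,
\[
\tfrac12\le\Delta w_1^j(B_1)\le C\int_{B_2}w_1^j\le C\,|\om_1^j\cap B_2|\,\sup_{B_2}w_1^j .
\]
Hence $|\om_1^j\cap B_2|$ is bounded below. Since $w_2^j=0$ on $\om_1^j$, Lemma \ref{lsup} applies to $w_2^j$ as well, and the claim follows.

Locally bounded families of subharmonic functions are precompact in $L^1_{loc}$. So along a further subsequence, $w_1^j-w_2^j\to V$ in $L^1_{loc}$, where $V$ is harmonic in $\ree$. Then $w_1^j\to V^+$ and $w_2^j\to V^-$, and by \eqref{eqTV}, $\sigma_j/m_j\to\Delta V^+$ weakly. In particular $\Delta V^+(\overline{B_1})\ge1$, so $V$ takes both signs. Let $Z:=\{V=0\}$.

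We next show that
\begin{equation}\label{eqkappa}
y\in Z\ \text{ and }\ \nabla V(y)\ne0\quad\Longrightarrow\quad\lim_{j\to\infty}\frac1{m_j}=|\nabla V(y)| .
\end{equation}
Write $p:=\nabla V(y)$ and $e:=p/|p|$. Let $\lambda=\tau>0$ be small, and choose $s>0$ so that
\[
\int_{B_4}\left|\frac{V(y+sX)}{s|p|}-e\cdot X\right|dX\le\frac\lambda2 .
\]
For large $j$, Lemma \ref{lgraph} applies to the pair $w_i^j(y+sX)/(s|p|)$. It yields a set $G_j\subset B(y,s)$ with $\sigma_j(G_j)\ge\alpha_ns^n/2$, on which $\big|k_1^j/m_j-|p|\big|\le C\lambda|p|$. Averaging over $G_j$, we get
\[
\left|\frac1{m_j}-|p|\right|\le C\lambda|p|+\frac2{\alpha_ns^n}\,\frac1{m_j}\int_{B(y,s)}|k_1^j-1|\,d\sigma_j .
\]
The last term tends to zero by \eqref{eqTV}. Since $\lambda$ is arbitrarily small, \eqref{eqkappa} follows.

We finish with the familiar touching ball argument for Bernoulli problems. Let $X\notin Z$, let $d:=\dist(X,Z)$, and let $y\in Z$ satisfy $|X-y|=d$. The function $|V|$ is positive and harmonic in $B(X,d)$, so by Harnack's inequality,
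\[
|V(X+t(y-X))|\ge2^{-n}(1-t)|V(X)|,\qquad0\le t<1 .
\]
Hence $|\nabla V(y)|\ge2^{-n}|V(X)|/d>0$. By \eqref{eqkappa}, the limit $\kappa:=\lim1/m_j$ exists in $(0,\infty)$, and $|V(X)|\le2^n\kappa\dist(X,Z)$ for every $X$. Thus $V$ has linear growth, and is therefore affine. By \eqref{eqkappa} again, $|\nabla V|=\kappa$. The lemma follows with $\ell:=V/\kappa$.
\end{proof}

\section{Proofs of Theorems \ref{T1} and \ref{T2}}

\begin{proof}[Proof of Theorem \ref{T1}, assuming Theorem \ref{T2}]
Let $K\subset E$ be compact, or let $K=E$ if $\log k_1,\log k_2\in VMO(d\sigma)$. For small $R$, the balls $B(x,R)$ with $x\in K$ avoid the poles, and
\[
\epsilon(R):=\sup_{x\in K}\big(\|\log k_1\|_{*,B(x,R)}+\|\log k_2\|_{*,B(x,R)}\big)\to0\quad\text{as }R\to0 .
\]
By Theorem \ref{T2}, $\nu$ exists $\sigma$-a.e., and for small $R$,
\[
\limsup_{r\to0}\,\sup_{x\in K}\big(\Theta(x,r)+\|\nu\|_{*,B(x,r)}\big)\le C\epsilon(R).
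\]
Letting $R\to0$, and using also part (1) of Theorem \ref{T2}, we obtain \eqref{eqT1} and the assertions about $\nu$.

Finally, let $X\notin E$, let $d:=\dist(X,E)$, and let $y\in E\cap\partial B(X,d)$. For small $r$, the set $B(X,d)\cap B(y,r)$ contains a ball of radius $r/2$, while $\Theta(y,r)<1/4$. Hence $B(X,d)$ meets $\om_1\cup\om_2$. Since this ball is connected and does not meet $E$, we have $X\in\om_1\cup\om_2$. Thus $\om_2=\ree\setminus\overline{\om_1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Consider a two phase pair in an open set $U$, and let $M\ge1$. We call a ball $B(x,r)$ \emph{$M$-good} if $x\in E$, $B(x,Mr)\subset U$, and
\[
\|\log k_1\|_{*,B(x,Mr)}+\|\log k_2\|_{*,B(x,Mr)}\le1/M .
\]
If $B(x,r)$ is $M$-good, $M'\le M$, $y\in E$, and $B(y,M's)\subset B(x,Mr)$, then $B(y,s)$ is $M'$-good.

In Steps 1--3 we argue by contradiction, with a sequence of pairs and of $M_j$-good balls, where $M_j\to\infty$. We always rescale these balls to $B_1$, and normalize the pairs as in Lemma \ref{lcomp}. To apply that lemma, we need then only check \eqref{eqgrowth}. We write $P$ for the limiting hyperplane $\{\ell=0\}$.

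\step{1}{There is $M_1=M_1(n)$ such that $\theta(x,r)\le2$ for every $M_1$-good ball.}

First, there is $M=M(n)\ge2$ such that $\theta(x,r)\le2$ whenever $B(x,r)$ is $M$-good and
\begin{equation}\label{eqstar}
\sigma(B(x,tr))\le2(5t)^{n+1}\sigma(B(x,r)),\qquad1\le t\le M/2 .
\end{equation}
Indeed, a sequence of counterexamples would satisfy \eqref{eqgrowth}. Along a subsequence, we would then have $\limsup\sigma_j(B_1)\le H^n(P\cap\overline{B_1})\le\alpha_n$, which is a contradiction.

Set $M_1:=3M$, and suppose that $B(x,r)$ is $M_1$-good, with $\theta(x,r)>2$. Then \eqref{eqstar} fails for some $t$. The set $E\cap B(x,tr)$ can be covered by at most $(5t)^{n+1}$ balls of radius $r/2$ centered in it. Hence there is $x_1\in E$ with
\[
|x_1-x|\le Mr/2,\qquad\sigma(B(x_1,r/2))\ge2\sigma(B(x,r)).
\]
In particular $\theta(x_1,r/2)>2$, and we may repeat the argument. With $x_0:=x$ and $r_l:=2^{-l}r$, we obtain points $x_l\in E$ such that
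\[
|x_{l+1}-x_l|\le Mr_l/2,\qquad\sigma(B(x_l,r_l))\ge2^l\sigma(B(x,r)).
\]
The construction never stops, since $|x_l-x|\le Mr$, so that $B(x_l,Mr_l)\subset B(x,2Mr)$ and each $B(x_l,r_l)$ is $M$-good. It follows that $\sigma(B(x,2Mr))=\infty$. This is impossible, because the closure of that ball lies in $U$.

\step{2}{There is $M_2=M_2(n)$ such that $\theta(x,r)\ge c_0:=2^{-n-1}$ for every $M_2$-good ball.}

We first choose $M_2\geq 5$ so that
\begin{equation}\label{equp}
\begin{gathered}
\text{if $B(y,s)$ is $M_2$-good and $\theta(y,s)\ge c_0$,}\\
\text{then $\theta(y,ts)\ge c_0$ for $2\le t\le4$.}
\end{gathered}
\end{equation}
If this were impossible, we would have a sequence with $\theta_j(0,1)\ge c_0$ and $\theta_j(0,t_j)<c_0$, where $t_j\to t\in[2,4]$. By Step 1, it satisfies \eqref{eqgrowth}. Since $\sigma_j(B_1)\ge c_0\alpha_n$, the hyperplane $P$ meets $\overline{B_1}$. Therefore, along a subsequence,
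\[
\liminf\sigma_j(B_{t_j})\ge H^n(P\cap B_t)\ge\alpha_n(t^2-1)^{n/2}\ge(3/4)^{n/2}\alpha_nt^n .
\]
This is a contradiction, since $(3/4)^{n/2}>c_0$.

Now $\limsup_{s\to0}\theta(y,s)\ge2^{-n}$ for $\sigma$-a.e.\ $y$, by \cite[Theorem 6.2]{M}. Let $y$ be such a point, and let $B(y,r)$ be $M_2$-good. Choose $s\le r/2$ with $\theta(y,s)\ge c_0$, and choose $l\ge0$ with $2^{l+1}s\le r\le2^{l+2}s$. Applying \eqref{equp} successively at the radii $s,2s,\dots,2^ls$, we get $\theta(y,r)\ge c_0$. For a general $M_2$-good ball $B(x,r)$, apply this to $B(y,r-|x-y|)\subset B(x,r)$, and let $y\to x$. This is possible because $\supp\sigma=E$.

\step{3}{For each $\delta>0$ there is $M(\delta)$, depending only on $n$ and $\delta$, such that every $M(\delta)$-good ball $B=B(x,r)$ satisfies}
\begin{equation}\label{eqstep3}
|\theta(x,r)-1|\le\delta,\qquad|\om_i\cap B|\ge|B|/4,\quad i=1,2 .
\end{equation}

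A sequence of counterexamples satisfies \eqref{eqgrowth}, by Steps 1 and 2. By Step 2 again, $\sigma_j(B_s)\ge c_0\alpha_ns^n$ for all $s\le1$ and all large $j$, so $0\in P$. Hence $\sigma_j(B_1)\to\alpha_n$ along a subsequence. We may assume that $u_1^j\to\ell^+$ and $u_2^j\to\ell^-$ a.e., and then Fatou's lemma gives $\liminf|\om_i^j\cap B_1|\ge|B_1|/2$. This contradiction proves \eqref{eqstep3}.

\smallskip
In the setting of the theorem, $B(x,r)$ is $M$-good for $M=\min(1/\epsilon,R/r)$. Thus Step 3 proves part (1). It also shows that $E\cap B(x,R/2)\subset\partial_*\om_1$ if $\epsilon$ is small, so that $\nu$ exists $\sigma$-a.e.\ in $B(x,R/2)$.

In Steps 4 and 5, we assume that $\epsilon$ and $r/R$ are at most a dimensional constant $\epsilon_1$, which we shall decrease finitely many times. We write
\[
g:=\log(k_1/k_2),\qquad\gamma:=\|g\|_{*,B(x,R)}\le\epsilon .
\]
We rescale so that $x=0$ and $r=1$; thus $\Lambda=\gamma+R^{-1/2}$. We also multiply $u_1$ and $u_2$ by constants, so that $\log k_1$ and $\log k_2$ have mean zero on $B_1$.

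\step{4}{There is a vector $p$, with $|p|\ge c$, such that}
\begin{equation}\label{eqstep4}
|v(X)-p\cdot X|\le C\Lambda\ \text{ a.e.\ in }B_4,\qquad|\Delta v|(B_4)\le C\Lambda .
\end{equation}
\emph{Moreover, $\Theta(0,1)\le C\Lambda$.}

Let $M_3:=M(1/2)$, and let $T$ be the largest power of $2$ not exceeding $R/(100M_3)$. For $\epsilon_1$ small, $T\ge2$, and every ball $B(y,s)$ with $y\in E\cap B_{10T}$ and $s\le50T$ is $M_3$-good. These balls satisfy \eqref{eqstep3} with $\delta=1/2$. In particular, $\sigma(B_{5t})\le D_0\sigma(B_t)$ for $t\le10T$, where $D_0:=3\cdot5^n$.

Let $1\le t\le10T$. Comparing averages over successive doubles of $B_1$, we obtain
\[
|(\log k_i)_{B_t}|\le C\epsilon\log(2t),\qquad|g_{B_t}|\le C\gamma\log(2t).
\]
Together with Lemma \ref{lexp}, this shows that for $\epsilon_1$ small,
\begin{equation}\label{eqki}
\left(\fint_{B_t}k_i^{8n}\,d\sigma\right)^{\frac1{8n}}\le Ct^{1/4},\qquad
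\left(\fint_{B_t}|e^g-1|^{8n}\,d\sigma\right)^{\frac1{8n}}\le C\gamma\,t^{1/4}.
\end{equation}
Set $\mu:=\Delta v=(k_1-k_2)\sigma$. Since $k_1-k_2=k_2(e^g-1)$, H\"older's inequality gives
\begin{equation}\label{eqmu}
\left(\fint_{B_t}|k_1-k_2|^{4n}\,d\sigma\right)^{\frac1{4n}}\le C\gamma\,t^{1/2},\qquad|\mu|(B_t)\le C\gamma\,t^{n+1/2}.
\end{equation}
This contains the second estimate in \eqref{eqstep4}. By \eqref{eqstep3}, each $u_i$ vanishes on at least a quarter of $B_{5T}$. So Lemma \ref{lsup} and \eqref{eqki} yield
\begin{equation}\label{eqsupv}
\sup_{B_{5T}}|v|\le CT^{3/2}.
\end{equation}

Let $v_t:=v*\phi_t$. The function $\cE_t-\cE_{2t}$ is supported in $\overline{B_{2t}}$, and its Laplacian is $\phi_t-\phi_{2t}$. Hence $v_t-v_{2t}=(\cE_t-\cE_{2t})*\mu$ in $B_4$, for $t=1,2,4,\dots,T/2$. By \eqref{eqker}, \eqref{eqmu} and \eqref{eqsupv}, we have in $B_4$
\[
|\nabla^2(v_t-v_{2t})|\le Ct^{-n-1}|\mu|(B_{6t})\le C\gamma\,t^{-1/2},\qquad|\nabla^2v_T|\le CT^{-1/2}.
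\]
Summing over $t$, we find that $|\nabla^2v_1|\le C\Lambda$ in $B_4$. Similarly, $v-v_1=(\cE-\cE_1)*\mu$, so for a.e.\ $X\in B_4$,
\[
|v(X)-v_1(X)|\le C\int_{B(X,1)}|X-y|^{1/2-n}\,|k_1-k_2|\,d\sigma(y)\le C\gamma .
\]
In the last inequality we used H\"older's inequality, \eqref{eqmu} with $t=5$, the bound $\sigma(B(X,s))\le Cs^n$ for $s\le1$, and the fact that $(n-\frac12)\frac{4n}{4n-1}<n$. Thus there is an affine function $L(X)=p\cdot X+b$ with
\[
|v-L|\le C_1\Lambda\quad\text{a.e.\ in }B_4 .
\]

On the open set $W:=B_4\cap\{L>C_1\Lambda\}$, we have $v>0$ a.e. Hence $u_2=0$ a.e.\ in $W$, and so $k_2\sigma=\Delta u_2$ vanishes on $W$. As $k_2>0$ $\sigma$-a.e., and $\supp\sigma=E$, it follows that $W\cap E=\emptyset$. Therefore $W\subset\om_1$. Likewise, $B_4\cap\{L<-C_1\Lambda\}\subset\om_2$. Since $0\in E$, we conclude that $|b|\le C_1\Lambda$, and this gives \eqref{eqstep4}. Next, by Jensen's inequality and our normalization,
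\[
\frac{\alpha_n}2\le\sigma(B_1)\le\int_{B_1}k_1\,d\sigma\le C\int_{B_2}v^+\,dX\le C(|p|+\Lambda).
\]
So $|p|\ge c$, if $\epsilon_1$ is small. The two inclusions above now show that $\Theta(0,1)\le C\Lambda$. This completes Step 4, and proves part (2).

\step{5}{Let $\Phi:=(\nu,\log k_1,\log k_2)$, and let $\eta:=\eta(n,D_0)$ be the constant in Lemma \ref{lJN}. There is a constant vector $c_{B(x,r)}$ such that}
\begin{equation}\label{eqstep5}
\sigma\big(\{y\in B(x,r):|\Phi(y)-c_{B(x,r)}|>C\Lambda\}\big)\le\eta\,\sigma(B(x,r)).
\end{equation}

This statement is unaffected by our normalizations. Let $\tau,\delta\in(0,1/2)$. By Step 4, the pair $u_1/|p|,u_2/|p|$ satisfies the hypotheses of Lemma \ref{lgraph}, with $e:=p/|p|$ and $\lambda:=C_2\Lambda/\tau$, provided that $\lambda\le\lambda_0$. Here $C_2$ is a dimensional constant. If also $B_1$ is $M(\delta)$-good, then the set $G$ of that lemma satisfies
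\[
\sigma(B_1\setminus G)\le\alpha_n\delta+C(\lambda+\tau).
\]
We first fix $\tau$ and $\delta$, and then $\epsilon_1$, all depending only on $n$, so that these conditions hold and the right hand side is at most $\eta\alpha_n/2\le\eta\,\sigma(B_1)$. On $G$, the function $\Phi$ differs from $(-e,\log|p|,\log|p|)$ by at most $C\lambda\le C\Lambda$. This proves \eqref{eqstep5}.

\step{6}{Proof of part \textup{(3)}.}

Take $\epsilon_0:=\epsilon_1/10$, and let $B(y,s)\subset B(x,5r)$ be centered on $E$. Then $B(y,R/2)\subset B(x,R)$, and $s/(R/2)\le\epsilon_1$. We may therefore apply the preceding steps with $y,s,R/2$ in place of $x,r,R$. We obtain $|\theta(y,s)-1|\le1/2$, and also \eqref{eqstep5} for $B(y,s)$, with $\Lambda$ increased by at most a factor of $4$.

If $Q\subset B(x,r)$ is a ball centered on $E$, then $5Q\subset B(x,5r)$. Hence Lemma \ref{lJN} applies to $\Phi$ on $Q$, with $D=D_0$ and $a=C\Lambda$. It gives
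\[
\fint_Q|\Phi-\Phi_Q|\,d\sigma\le2\fint_Q|\Phi-c_Q|\,d\sigma\le C\Lambda,
\]
which is the estimate in part (3).
\end{proof}

\begin{remark}\label{rsharp}
The linear rate in Theorem \ref{T2} and Corollary \ref{c1} cannot be improved. Write points of $\ree$ as $(z,y)\in\mathbb C\times\re^{n-1}$. For small $t>0$, let $\om_1$ be the wedge $\{0<\arg z<\pi+t\}$, and let $\om_2$ be its exterior. The Poisson kernels with poles at infinity are constant multiples of
\[
|z|^{-t/(\pi+t)}\qquad\text{and}\qquad|z|^{t/(\pi-t)} .
\]
Hence the $BMO$ norms of $\log k_1$, $\log k_2$ and $\log(k_1/k_2)$ are all comparable to $t$. So are $\|\nu\|_{BMO}$ and $\Theta(0,r)$.

Nor can the smallness of $\epsilon$ be omitted, as the following well known example shows (see \cite{PT}). Let $u_1=q^+$ and $u_2=q^-$, where $q=X_1^2+X_2^2-X_3^2-X_4^2$ in $\re^4$. Then $k_1=k_2=2|X|$, so $\log k_i\in BMO$ and $\log(k_1/k_2)=0$, but $\nu\notin VMO_{loc}$.
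\end{remark}

\end{document}
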